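\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\begin{document}

\title{Solutions of $x^{q}=1$ in finite and profinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If $q$ is not squarefree, the solutions of $x^{q}=1$ in a profinite group can form a set of positive measure with empty interior. Unless $q$ is the square of a prime, this happens in a $3$-generator group. This disproves a conjecture of L\'evai and Pyber. In a finite group the proportion of solutions can be arbitrarily close to $1$ without being equal to $1$. 20E18, 20D15, 20P05.
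\end{abstract}

\section{Introduction}

\subsection{The main result}

For a group $G$ and a positive integer $q$ put
\[
\Omega_{q}(G)=\left\{ x\in G\mid x^{q}=1\right\} .
\]
When $G$ is finite or profinite, $\mu_{q}(G)$ denotes the normalized Haar measure of this set.

Nikolov and Segal \cite{NS} showed that the \emph{values} of the power map are well behaved: in a finitely generated profinite group they generate an open subgroup, in boundedly many steps. L\'evai and Pyber conjectured that its \emph{fibre} over $1$ is well behaved too, in every profinite group: if $\mu_{q}(G)>0$ then $\Omega_{q}(G)$ should contain a coset of an open subgroup (\cite{LP}; \cite{KN}, Problem 14.53). We show that this is false, even for finitely generated groups.

\begin{theorem}
\label{main}Let $q$ be a positive integer that is not squarefree.
\begin{enumerate}
\item[(i)] For each $\varepsilon>0$ there is a soluble profinite group $G$ such that $\mu_{q}(G)>1-\varepsilon$ and $\Omega_{q}(G)$ has empty interior.
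\item[(ii)] If $q$ is not the square of a prime, there is a soluble $3$-generator profinite group $G$ such that $\mu_{q}(G)>0$ and $\Omega_{q}(G)$ has empty interior.
\end{enumerate}
When $q$ is a power of a prime $p$, these groups may be taken to be pro-$p$.
\end{theorem}

The smallest cases are $q=4$ in (i) and $q=8$ in (ii). Behind part (i) lies

\begin{corollary}
\label{gap}If $q$ is not squarefree, then for each $\varepsilon>0$ there is a finite group $G$ with $1-\varepsilon<\mu_{q}(G)<1$.
\end{corollary}

This answers in the negative Dixon's question \cite{D} whether a law that holds in a finite group with probability close enough to $1$ must hold identically.

The situation changes when the number of generators is bounded. As $G$ ranges over the finite $d$-generator groups, let
\begin{itemize}
\item $\beta(d,q)$ be the largest order of a group $G$ of exponent dividing $q$;
\item $\gamma(d,q)$ be the infimum of the non-zero values of $1-\mu_{q}(G)$;
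\item $f(d,q)$ be the least $n$ such that each element of $G^{q}=\langle x^{q}\mid x\in G\rangle$ is always a product of $n$ $q$th powers;
\item $\delta(d,q)$ be the least $n$ such that $G^{q}$ is always generated by $n$ $q$th powers.
\end{itemize}
The first number is finite by the solution of the Restricted Burnside Problem \cite{Z1}, \cite{Z2}. Using this, Mann and Mart\'{\i}nez \cite{MM} proved that $\gamma(d,q)>0$, and Nikolov and Segal \cite{NS} proved that $f(d,q)$ and $\delta(d,q)$ are finite. Our examples give bounds in the other direction.

\begin{theorem}
\label{bounds}Let $p$ be a prime, let $d,m\geq1$, and put $q=p^{2}m$ and $k=\beta(d,m)/m$. Then
\[
\gamma(d+1,q)<p^{1-k},\qquad f(d+1,q)\geq p^{k-1},\qquad\delta(d+1,q)\geq p^{k-1}.
\]
Also $\gamma(d,p^{2})<p^{1-d}$, while $f(d,p^{2})$ and $\delta(d,p^{2})$ are at least $p^{d-1}$.
\end{theorem}

Schreier's formula gives $\beta(d,p^{j+1})\geq p^{\beta(d,p^{j})}$ for $d\geq2$. So for fixed $j\geq2$ the functions $f(d,p^{j})$, $\delta(d,p^{j})$ and $1/\gamma(d,p^{j})$ grow at least like a tower of $j-1$ exponentials in $d$. For $f$, this is a quantitative counterpart of Jaikin-Zapirain's observation (\cite{JZ}, \S5.1) that bounded width of $x^{p^{n+1}}$ implies a positive solution of the Restricted Burnside Problem for exponent $p^{n}$.

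\subsection{Wider implications}

All these results come from one construction, in which the $p^{2}$th powers are independent of one another in a strong sense. By a \emph{line} we mean a one-dimensional subspace.

\begin{theorem}
\label{key}Let $p$ be a prime and $E=\F_{p}^{r}$, where $r\geq1$. There exist an $r$-generator finite $p$-group $H$, an epimorphism $\pi:H\rightarrow E$ whose kernel is nilpotent of class at most $p$, and a subgroup $Z\leq\mathrm{Z}(H)\cap\ker\pi$ such that
\begin{enumerate}
\item[(a)] $Z$ is elementary abelian, with a basis $\{c_{L}\}$ indexed by the lines $L$ of $E$;
\item[(b)] $x^{p^{2}}=1$ if $\pi(x)=0$;
\item[(c)] $x^{p^{2}}$ generates $\langle c_{L}\rangle$ if $\pi(x)$ spans $L$.
\end{enumerate}
\end{theorem}

By factoring out some of the $c_{L}$ we can prescribe the solutions of $x^{p^{2}}=1$ at will.

\begin{corollary}
\label{any}Let $S$ be a non-empty closed subset of $\F_{p}^{\mathbb{N}}$ that is stable under scalar multiplication. Then there exist a pro-$p$ group $G$ and a continuous epimorphism $\pi:G\rightarrow\F_{p}^{\mathbb{N}}$ such that $\Omega_{p^{2}}(G)=\pi^{-1}(S)$.
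\end{corollary}

If instead we identify all the $c_{L}$, we find that the Restricted Burnside Problem has a negative answer once the law is imposed only on most of the elements.

\begin{theorem}
\label{burn}Let $p$ be a prime and $r\geq2$. There exist an infinite $r$-generator group $\Gamma$, virtually abelian and residually a finite $p$-group, and an epimorphism $\pi:\Gamma\rightarrow\F_{p}^{r}$ such that every element outside $\ker\pi$ has order $p^{3}$.
\end{theorem}

Thus there are finite $r$-generator $p$-groups of arbitrarily large exponent in which $x^{p^{3}}=1$ holds with probability at least $1-p^{-r}$, and holds for every primitive word in the generators. Malestein and Putman \cite{MP} constructed finite $p$-groups having a representation in which no primitive word has eigenvalue $1$, with an exponent that grows with $r$. The proof of Theorem \ref{burn} does this with exponent $p^{3}$ for every $r$.

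A periodic profinite group is locally finite, by Zelmanov \cite{Z3}, and has finite exponent, by the recent theorem of Peng and Yang \cite{PY}. In contrast, a power law that holds with positive probability need not make even one open coset periodic.

\begin{corollary}
\label{dense}Let $q$ be divisible by $p^{3}$, where $p$ is a prime.
\begin{enumerate}
\item[(i)] For each $\varepsilon>0$ there is a pro-$p$ group $G$ with $\mu_{q}(G)>1-\varepsilon$ in which the elements of infinite order are dense.
\item[(ii)] If $q\neq p^{3}$, there is a $3$-generator profinite group $G$ with $\mu_{q}(G)>0$ in which the elements of infinite order are dense.
\end{enumerate}
\end{corollary}

Three things are not settled here. The first is the conjecture for squarefree $q>3$. For a prime $p$ it would imply a bound for the index of a non-trivial Hughes subgroup of a finite $p$-group, which is an old problem (see \cite{AM}). The second is the finitely generated case when $q=p^{2}$. The third is whether $\mu_{q}(G)>0$ forces $G$ to satisfy \emph{some} law; our examples are all soluble.

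\bigskip

The proofs are elementary and do not use the classification of finite simple groups. The solution of the Restricted Burnside Problem is needed only to define $\beta(d,m)$. For $p=2$, the idea behind Theorem \ref{key} comes from the varieties without a finite basis found by Bryant \cite{B} and Kleiman \cite{K}, where commutators $[b,b^{z}]$ are made central and independent as $z$ varies. The passage from a fixed-point-free representation to an infinite group in Theorem \ref{burn} is standard; compare \cite{MP}.

The conjecture was proved for $q=2$ in \cite{LP} and for $q=3$ in \cite{AM}. Its analogue for arbitrary words holds for finitely generated linear groups \cite{LS} and for compact analytic groups over non-archimedean local fields \cite{KOTVW}. Fibres of word maps with positive measure and empty interior were recently found by de las Heras, Toti and Vannacci \cite{HTV}, in their study of Engel words.

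\section{Preliminary results}

Throughout, $p$ is a fixed prime. In a profinite group, generation means topological generation. We shall use Burnside's basis theorem in this form: if $K$ is an $r$-generator pro-$p$ group and $\pi:K\rightarrow\F_{p}^{r}$ is a continuous epimorphism, then no proper closed subgroup of $K$ is mapped onto $\F_{p}^{r}$.

Groups act on the left. In a semidirect product $N\rtimes A$ we write ${}^{a}b=aba^{-1}$ for $b\in N$ and $a\in A$, so that
\begin{equation}
(ba)^{n}=b\cdot{}^{a}b\cdots{}^{a^{n-1}}b\cdot a^{n}. \label{power}
\end{equation}
If $A$ is finite, $K^{A}$ denotes the group of functions $A\rightarrow K$, with the action $({}^{a}b)(y)=b(ya)$. If $b\in K^{A}$, $s\in A$ and $s^{m}=1$, then (\ref{power}) shows that $(bs)^{m}$ lies in $K^{A}$ and that
\begin{equation}
(bs)^{m}(y)=b(y)\,b(ys)\cdots b(ys^{m-1})\qquad(y\in A). \label{wreath}
\end{equation}

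\begin{lemma}
\label{product}Let $G$ be the Cartesian product of profinite groups $G_{1},G_{2},\ldots$. Then
\[
\mu_{q}(G)\geq1-\sum_{i}\left( 1-\mu_{q}(G_{i})\right) .
\]
If $\Omega_{l}(G_{i})\neq G_{i}$ for every $i$, then $\Omega_{l}(G)$ has empty interior.
\end{lemma}

\begin{proof}
We have $\Omega_{q}(G)=\prod\Omega_{q}(G_{i})$, which gives the inequality. The second claim holds because a basic open set restricts only finitely many coordinates.
\end{proof}

The next lemma supplies the top of our finitely generated examples. For $m\geq2$ put
\[
M=\Z_{p}[X]/(1+X+\cdots+X^{m-1}),\qquad D_{m}=M\rtimes\langle\sigma\rangle,
\]
where $\sigma$ has order $m$ and acts as multiplication by $X$. Then $D_{m}$ is a metabelian profinite group, generated by $\sigma$ and $1\in M$, and it is pro-$p$ if $m$ is a power of $p$. Let $\Sigma$ be the union of the cosets $M\sigma^{j}$ with $j$ prime to $m$. This is a non-empty open and closed subset of $D_{m}$.

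\begin{lemma}
\label{top}Every $s\in\Sigma$ satisfies $s^{m}=1$. The elements of infinite order are dense in $D_{m}\setminus\Sigma$.
\end{lemma}

\begin{proof}
Let $t\in M$ and $e=\gcd(j,m)$. By (\ref{power}),
\[
(t\sigma^{j})^{m}=ht,\qquad\text{where }h=e\,(1+X^{e}+\cdots+X^{m-e}).
\]
If $e=1$ then $h=0$ in $M$. If $e>1$ then $h\neq0$, because $1,X,\ldots,X^{m-2}$ is a $\Z_{p}$-basis of $M$. In that case the kernel of $t\mapsto ht$ has smaller rank than $M$, so it is nowhere dense. For $t$ outside this kernel, $ht$ has infinite order.
\end{proof}

\section{The power map}

Let $E=\F_{p}^{r}$, and let $R$ be the ring of all functions $E\rightarrow\F_{p}$. The group $E$ acts on $R$ by $({}^{z}u)(e)=u(e+z)$. We first deal with a single line $L=\langle w\rangle$ of $E$.

Form the truncated skew polynomial ring
\[
\Lambda=R\oplus RY\oplus\cdots\oplus RY^{p},\qquad Yu=({}^{w}u)Y\quad(u\in R),\qquad Y^{p+1}=0.
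\]
Since translations commute, the action of $E$ on coefficients is an action by ring automorphisms of $\Lambda$. Put
\[
U=1+RY+\cdots+RY^{p}.
\]
This is an $E$-invariant finite $p$-group of class at most $p$. For $b\in U$ let $\partial b\in R$ be the coefficient of $Y$ in $b$. Then $\partial$ is an $E$-equivariant epimorphism from $U$ to the additive group of $R$. As $\Lambda$ has characteristic $p$ and $Y^{p+1}=0$,
\begin{equation}
b^{p}=1+(b-1)^{p}=1+\Big(\prod_{j=0}^{p-1}{}^{jw}(\partial b)\Big)Y^{p}. \label{pth}
\end{equation}
The coefficient of $Y^{p}$ here is constant on the cosets of $L$. So $b^{p}$ lies in
\[
C=\left\{ 1+uY^{p}\mid u\text{ is constant on the cosets of }L\right\} ,
\]
which is an $E$-invariant central subgroup of $U$.

Define $\tau:C\rightarrow\F_{p}$ and $\eta:U\rtimes E\rightarrow\F_{p}$ by
\[
\tau(1+uY^{p})=\sum_{e+L\in E/L}u(e),\qquad\eta(bz)=\sum_{e\in E}(\partial b)(e)\quad(b\in U,\ z\in E).
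\]
Both sums are unchanged by translation. Hence $\tau$ is an $E$-invariant epimorphism, and $\eta$ is a homomorphism. Moreover $\eta(U)=\F_{p}$ and $\eta(C)=0$.

\begin{lemma}
\label{line}Let $x=bz$ with $b\in U$ and $z\in E$. Then $x^{p^{2}}\in C$, and
\[
\tau(x^{p^{2}})=\begin{cases}\eta(x)&\text{if }z\text{ spans }L,\\ 0&\text{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}
By (\ref{power}), $x^{p}$ lies in $U$ and $\partial(x^{p})=v$, where
\[
v=\sum_{i=0}^{p-1}{}^{iz}(\partial b).
\]
By (\ref{pth}), $x^{p^{2}}=1+uY^{p}\in C$ with $u=\prod_{j=0}^{p-1}{}^{jw}v$. Note that $v$, and hence $u$, is invariant under translation by $z$.

\emph{Case 1.} Suppose that $z=0$. Then $v=p\,\partial b=0$, so $u=0$.

\emph{Case 2.} Suppose that $z\notin L$. Then $u$ is constant on the cosets of $L+\langle z\rangle$. Each of these is a union of $p$ cosets of $L$, so $\tau(x^{p^{2}})=0$.

\emph{Case 3.} Suppose that $z$ spans $L$. Then $v(e)$ is the sum of $\partial b$ over the coset $e+L$. In particular ${}^{w}v=v$, and so $u=v^{p}=v$. Summing over the cosets of $L$ gives $\tau(x^{p^{2}})=\eta(x)$.
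\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
For each line $L$ carry out the above construction, and choose a linear map $\lambda_{L}:E\rightarrow\F_{p}$ that is non-zero on $L$. The set
\[
\left\{ bz\in U\rtimes E\mid\eta(bz)=\lambda_{L}(z)\right\}
\]
is a subgroup containing $C$. It projects onto $E$ because $\eta(U)=\F_{p}$. Let $H_{L}$ be its quotient by the normal subgroup $\ker\tau$, and let $\pi_{L}:H_{L}\rightarrow E$ be the induced epimorphism. The image of $C$ in $H_{L}$ is central of order $p$; let $c_{L}$ be its generator on which $\tau$ takes the value $1$. By Lemma \ref{line}, for $x\in H_{L}$ and $z=\pi_{L}(x)$ we have
\begin{equation}
x^{p^{2}}=\begin{cases}c_{L}^{\lambda_{L}(z)}\neq1&\text{if }z\text{ spans }L,\\ 1&\text{otherwise.}\end{cases} \label{HL}
\end{equation}

Now let $H^{\ast}$ be the group of all tuples $(x_{L})\in\prod_{L}H_{L}$ such that $\pi_{L}(x_{L})$ is independent of $L$, and let $\pi:H^{\ast}\rightarrow E$ send a tuple to this common value. Then $\pi$ is onto, and its kernel has class at most $p$. The kernel contains $Z=\prod_{L}\langle c_{L}\rangle$, which is central in $H^{\ast}$. A non-zero vector spans exactly one line, so (\ref{HL}) shows that (b) and (c) hold in $H^{\ast}$.

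Finally, let $H$ be generated by $r$ elements of $H^{\ast}$ that map to a basis of $E$. Then $\pi(H)=E$, and $H$ contains $Z$ by (c).
\end{proof}

Let $S\subseteq E$ be non-empty and stable under scalars. Put
\[
H(S)=H/\left\langle c_{L}\mid L\subseteq S\right\rangle ,
\]
and write $\pi$ also for the induced map $H(S)\rightarrow E$. Then $H(S)$ is an $r$-generator $p$-group of derived length at most $p+1$, and
\begin{equation}
\Omega_{p^{2}}(H(S))=\pi^{-1}(S). \label{HS}
\end{equation}
We write $K_{r}$ for $H(S)$ when $S$ consists of all vectors of $\F_{p}^{r}$ except the non-zero vectors of one line. Thus
\begin{equation}
1-\mu_{p^{2}}(K_{r})=(p-1)p^{-r}. \label{Kr}
\end{equation}

\begin{proof}[Proof of Corollary \ref{any}]
For $v\in\F_{p}^{\mathbb{N}}$ let $v_{r}\in\F_{p}^{r}$ consist of the first $r$ coordinates of $v$, and put $S_{r}=\{v_{r}\mid v\in S\}$. Let
\[
G=\Big\{(v,x_{1},x_{2},\ldots)\in\F_{p}^{\mathbb{N}}\times\prod_{r}H(S_{r})\ \Big|\ \pi(x_{r})=v_{r}\text{ for all }r\Big\}.
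\]
This is a pro-$p$ group, and it projects onto $\F_{p}^{\mathbb{N}}$. By (\ref{HS}), an element lying over $v$ has trivial $p^{2}$th power if and only if $v_{r}\in S_{r}$ for all $r$. As $S$ is closed, this means that $v\in S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{burn}]
Let $K=H/\langle c_{L}c_{L'}^{-1}\mid L,L'\text{ lines}\rangle$, and let $c$ be the common image of the $c_{L}$. Then $c$ is central of order $p$, and $h^{p^{2}}$ generates $\langle c\rangle$ for every $h\in K$ with $\pi(h)\neq0$. Put
\[
\nu=1+c+\cdots+c^{p-1},\qquad V=\Z K/\nu\Z K.
\]
Since $\Z K$ is a free $\Z\langle c\rangle$-module, $V$ is a non-zero free abelian group of finite rank. Extend $\pi$ to $V\rtimes K$ by setting $\pi(V)=0$. If $h\in K$ and $\pi(h)\neq0$, then
\[
\sum_{i=0}^{p^{3}-1}h^{i}=\nu\sum_{i=0}^{p^{2}-1}h^{i}
\]
annihilates $V$. This has two consequences. By (\ref{power}), every element of the coset $Vh$ has order $p^{3}$. Also $h$ fixes no non-zero vector of $V\otimes\mathbb{Q}$.

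Let $h_{1},\ldots,h_{r}$ generate $K$; their images form a basis of $E$. Choose $0\neq v\in V$ and put
\[
\Gamma=\langle vh_{1},h_{2},\ldots,h_{r}\rangle\leq V\rtimes K.
\]
Then $\pi(\Gamma)=E$ and $\Gamma$ is virtually abelian. It is residually a finite $p$-group because $\bigcap_{n}p^{n}V=0$.

The group $V\rtimes K$ acts on $V\otimes\mathbb{Q}$ by affine maps, and every finite subgroup fixes a point, namely the barycentre of an orbit. But $h_{2}$ fixes only $0$, while $vh_{1}$ moves $0$. Hence $\Gamma$ is infinite.
\end{proof}

Let $\overline{\Gamma}_{r}$ be the closure of $\Gamma$ in $(V\otimes\Z_{p})\rtimes K$. This is an $r$-generator pro-$p$ group that maps onto $\F_{p}^{r}$. By the same calculation, $x^{p^{3}}=1$ for every $x$ outside the kernel of this map. Since $\Gamma\cap V\neq0$, the group $\overline{\Gamma}_{r}$ contains elements of infinite order.

\section{Generators}

In this section we trade the many generators of $H$ for a larger exponent. We do so by spreading the generators over the coordinates of a single element of a wreath product.

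\begin{proposition}
\label{finite}Let $q=p^{2}m$. Let $A$ be a finite $d$-generator group of exponent dividing $m$ that contains an element of order $m$, and put $k=|A|/m$. Then there are finite $(d+1)$-generator groups $G$ and $G^{\ast}$, each an extension of a $p$-group of derived length at most $p+1$ by $A$, such that
\begin{enumerate}
\item[(i)] $0<1-\mu_{q}(G)<p^{1-k}$;
\item[(ii)] $(G^{\ast})^{q}$ cannot be generated by fewer than $p^{k-1}$ $q$th powers, and it contains an element that is not a product of fewer than $p^{k-1}$ $q$th powers.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Theorem \ref{key} with $E$ the additive group of the group algebra $\F_{p}A$. Choose $g\in H^{A}$ such that $\pi(g(a))=a$ for all $a\in A$, and put
\[
B=\langle{}^{a}g\mid a\in A\rangle,\qquad G^{\ast}=B\rtimes A=\langle g,A\rangle.
\]
Define $\rho:B\rightarrow E$ by $\rho(b)=\pi(b(1))$. Since $\rho({}^{a}g)=a$, this is an epimorphism. Moreover $\pi(b(y))=y\rho(b)$ for all $b\in B$ and $y\in A$, because this holds when $b={}^{a}g$.

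Let $x=bs$ with $b\in B$ and $s\in A$. By (\ref{wreath}),
\begin{equation}
\pi\left( x^{m}(y)\right) =yN_{s}\rho(b),\qquad\text{where }N_{s}=1+s+\cdots+s^{m-1}\in\F_{p}A. \label{norm}
\end{equation}
Also $x^{q}(y)=x^{m}(y)^{p^{2}}\in Z$.

If $s$ has order $n$, then $N_{s}$ is $m/n$ times the sum of the elements of $\langle s\rangle$. So either $N_{s}E=0$, or $N_{s}E$ has as a basis the sums of the right cosets of $\langle s\rangle$. In the second case $N_{s}E$ has dimension $|A|/n\geq k$, and it contains the line $L_{0}$ spanned by $\sum_{a\in A}a$. The second case occurs when $n=m$.

To prove (i), let $Z_{0}=\langle c_{L}\mid L\neq L_{0}\rangle$ and $G=G^{\ast}/(B\cap Z_{0}^{A})$. Left multiplication by $A$ fixes $L_{0}$ pointwise. So (\ref{norm}) shows that the image of $x^{q}$ in $G$ is non-trivial if and only if $N_{s}\rho(b)$ spans $L_{0}$. For fixed $s$, the proportion of $b\in B$ with this property is $0$ in the first case, and
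\[
\frac{p-1}{|N_{s}E|}<p^{1-k}
\]
in the second. This gives (i).

To prove (ii), consider the homomorphism $(G^{\ast})^{q}\rightarrow Z$ given by evaluation at $1\in A$. It sends each $q$th power into one of the subgroups $\langle c_{L}\rangle$. Take $s$ of order $m$. By (\ref{norm}), for each line $L\subseteq N_{s}E$ some $q$th power is sent to a generator of $\langle c_{L}\rangle$. There are $(p^{k}-1)/(p-1)\geq p^{k-1}$ such lines. So the image has rank at least $p^{k-1}$, and it contains an element with at least $p^{k-1}$ non-zero coordinates in the basis $\{c_{L}\}$. Both claims follow.
\end{proof}

We can now prove Theorem \ref{bounds}. For the first assertion take $A$ in Proposition \ref{finite} to be the $d$-generator restricted Burnside group of exponent $m$. It maps onto the cyclic group of order $m$, so it has an element of order $m$. The bound for $\gamma(d,p^{2})$ follows from (\ref{Kr}). The bounds for $f(d,p^{2})$ and $\delta(d,p^{2})$ follow from Theorem \ref{key} with $r=d$: there $H^{p^{2}}=Z$ has rank $(p^{d}-1)/(p-1)$, and each $p^{2}$th power lies in some $\langle c_{L}\rangle$.

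Next let $q=p^{2}m$. If $m=1$, consider the groups $K_{r}$ as $r\rightarrow\infty$. If $m>1$, consider the groups $G$ of Proposition \ref{finite} with $A=(\Z/m\Z)^{d}$, as $d\rightarrow\infty$. In either case we obtain finite groups of derived length at most $p+2$ for which $1-\mu_{q}$ is positive and tends to $0$. They are $p$-groups if $q$ is a power of $p$. This proves Corollary \ref{gap}. Applying Lemma \ref{product} to a subsequence gives Theorem \ref{main}(i).

In the same way, Corollary \ref{dense}(i) holds with $G=\prod_{r\geq r_{0}}\overline{\Gamma}_{r}$ for large $r_{0}$. Indeed $1-\mu_{q}(\overline{\Gamma}_{r})\leq p^{-r}$, and each of the closed sets $\Omega_{l}(G)$ has empty interior. By Baire's theorem the complement of their union is dense.

\bigskip

It remains to carry this out inside a single finitely generated group.

\begin{proposition}
\label{three}Let $m\geq2$ and $n\geq1$. Suppose given, for each $r\geq2$, an $r$-generator pro-$p$ group $P_{r}$, a continuous epimorphism $\pi:P_{r}\rightarrow\F_{p}^{r}$ and a line $L_{r}$ of $\F_{p}^{r}$, such that $x^{n}=1$ whenever $\pi(x)\notin L_{r}$. Then there is a $3$-generator profinite group $G=B\rtimes D_{m}$, where $B$ is a closed subgroup of a Cartesian product of copies of the $P_{r}$, such that
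\begin{enumerate}
\item[(i)] $\mu_{mn}(G)>0$;
\item[(ii)] if $\Omega_{l}(P_{r})\neq P_{r}$ for every $r$, then $\Omega_{ml}(G)$ has empty interior.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $D=D_{m}$. For $k\geq1$ put $S_{k}=p^{k}M\setminus p^{k+1}M$. These sets are non-empty, open and pairwise disjoint. For an integer $e_{k}>k$, let $A_{k}=D/p^{e_{k}}M$ and let $r_{k}$ be the number of cosets of $p^{e_{k}}M$ that make up $S_{k}$. The ratio $r_{k}/|A_{k}|$ is positive and does not depend on $e_{k}$. So we may choose $e_{k}$ so large that $r_{k}\geq2$ and
\begin{equation}
|A_{k}|\,p^{1-r_{k}}<2^{-k-1}. \label{small}
\end{equation}

We regard functions on $A_{k}$ as functions on $D$. Choose $g_{k}\in P_{r_{k}}^{A_{k}}$ so that $g_{k}(a)=1$ for $a\notin S_{k}$, and so that the values $\pi(g_{k}(a))$ for $a\in S_{k}$ form a basis of $\F_{p}^{r_{k}}$. The group $D$ acts continuously on the pro-$p$ group $\prod_{k}P_{r_{k}}^{A_{k}}$, whose elements we write as $b=(b_{k})$. Put $g=(g_{k})$, let $B$ be the closed subgroup generated by $\{{}^{a}g\mid a\in D\}$, and let $G=B\rtimes D$. Then $G$ is generated by $g$ and two generators of $D$.

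\medskip

\emph{Proof of (i).} Fix $s\in\Sigma$. Then $s^{m}=1$ by Lemma \ref{top}, and $s^{i}\notin M$ for $0<i<m$. For $k\geq1$ and $y\in D$ define a continuous homomorphism
\[
\nu_{k,y}:B\rightarrow\F_{p}^{r_{k}},\qquad\nu_{k,y}(b)=\sum_{i=0}^{m-1}\pi\left( b_{k}(ys^{i})\right) .
\]
It depends only on $k$ and the image of $y$ in $A_{k}$. By (\ref{wreath}), $\nu_{k,y}(b)$ is the image under $\pi$ of the $(k,y)$-coordinate of $(bs)^{m}$.

We claim that $\nu_{k,y}$ is onto. Let $t\in S_{k}$ and $a=y^{-1}t$. For $0<i<m$ the element $ys^{i}a=(ys^{i}y^{-1})t$ lies outside $M$, so $g_{k}$ is trivial there. Therefore $\nu_{k,y}({}^{a}g)=\pi(g_{k}(t))$, and these vectors span $\F_{p}^{r_{k}}$.

It follows that $\{b\in B\mid\nu_{k,y}(b)\in L_{r_{k}}\}$ has measure $p^{1-r_{k}}$ in $B$. By (\ref{small}), the union of all these sets has measure less than $1/2$. If $b$ lies outside this union, then every coordinate of $(bs)^{m}$ has trivial $n$th power, so $(bs)^{mn}=1$. Haar measure on $G$ is the product of the Haar measures on $B$ and $D$. Hence $\mu_{mn}(G)$ is at least half the measure of $\Sigma$ in $D$, which is positive.

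\medskip

\emph{Proof of (ii).} Suppose that $\Omega_{ml}(G)$ contains a non-empty open set $O$. The projection of $O$ to $D$ is open and consists of elements of finite order. By Lemma \ref{top} it lies in $\Sigma$. So $O$ contains a set $Nb's$, where $s\in\Sigma$, $b'\in B$ and $N$ is an open normal subgroup of $B$.

Let $B_{M}$ be the closed subgroup generated by $\{{}^{a}g\mid a\in M\}$, and put $N_{M}=N\cap B_{M}$. Define continuous homomorphisms
\[
\theta_{k}:B_{M}\rightarrow P_{r_{k}},\qquad\theta_{k}(b)=b_{k}(1).
\]
We claim that $\theta_{k}(N_{M})=P_{r_{k}}$ for some $k$. If not, Burnside's basis theorem gives for every $k$ a non-zero linear form $\lambda_{k}$ on $\F_{p}^{r_{k}}$ such that $\chi_{k}=\lambda_{k}\pi\theta_{k}$ vanishes on $N_{M}$. For $a\in M$ we have
\[
\chi_{k}({}^{a}g)=\lambda_{k}\pi(g_{k}(a)).
\]
This is zero for $a\notin S_{k}$, and non-zero for some $a\in S_{k}$. As the sets $S_{k}$ are disjoint, the $\chi_{k}$ are infinitely many distinct homomorphisms from the finite group $B_{M}/N_{M}$ to $\F_{p}$. This is absurd, and the claim follows.

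Fix such a $k$. Every $b\in B_{M}$ satisfies $b_{k}(y)=1$ for $y\notin M$, since this holds f or the generators of $B_{M}$. In particular $b_{k}(s^{i})=1$ for $0<i<m$. By (\ref{wreath}), the $(k,1)$-coordinate of $(bb's)^{m}$ is therefore
\[
\theta_{k}(b)\cdot b_{k}'(1)\,b_{k}'(s)\cdots b_{k}'(s^{m-1}).
\]
As $b$ runs over $N_{M}$, this takes every value in $P_{r_{k}}$. But $bb's\in O$, so $(bb's)^{ml}=1$. Thus $\Omega_{l}(P_{r_{k}})=P_{r_{k}}$, contrary to hypothesis.
\end{proof}

To deduce Theorem \ref{main}(ii), write $q=p^{2}m$ with $m\geq2$. Apply Proposition \ref{three} with $P_{r}=K_{r}$ and $n=l=p^{2}$, taking for $L_{r}$ the line used to define $K_{r}$. The hypotheses hold by (\ref{HS}). The group $B$ has derived length at most $p+1$, so $G$ is soluble, and $G$ is pro-$p$ when $q$ is a power of $p$.

To deduce Corollary \ref{dense}(ii), write $q=p^{3}m$ with $m\geq2$. Apply Proposition \ref{three} with $P_{r}=\overline{\Gamma}_{r}$, $n=p^{3}$ and any choice of the lines $L_{r}$. Now the hypothesis of (ii) holds for every $l$. So each set $\Omega_{l}(G)\subseteq\Omega_{ml}(G)$ has empty interior, and Baire's theorem shows that the elements of infinite order are dense.

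\end{document}
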